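\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\ddbar}{\overline\partial}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Pseudoconvex domains without holomorphic functions]
{Weakly pseudoconvex domains without holomorphic functions in projective manifolds}
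\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a projective manifold of dimension $n\geq3$. We show that some smooth projective modification of $V$ contains a domain $M$ with smooth connected boundary $X$, weakly pseudoconvex everywhere and strongly pseudoconvex almost everywhere, on which every holomorphic function is constant. Hence the Grauert--Riemenschneider conjecture for domains, which is true in the presence of a transversal circle action, fails in projective manifolds, and it fails in every birational class of dimension at least three. The proof is based on a one-sided normal form for the neighborhood of a nodal rational curve with contracting flat normal bundle.
\end{abstract}

\maketitle \tableofcontents

\section{Introduction and statement of the main results}\label{s-intro}

\subsection{Introduction}
Let $M$ be a relatively compact domain with smooth boundary $X$ in a complex manifold $M'$ of dimension $n$. If $X$ is strongly pseudoconvex, then $M$ is holomorphically convex by Grauert's theorem \cite{Gr58}. If $X$ is Levi flat, all holomorphic functions on $M$ can be constant. The basic question between these two cases is whether one strongly pseudoconvex point on a weakly pseudoconvex boundary is enough to produce holomorphic functions. The expected answer is the following form of the Grauert--Riemenschneider conjecture (see Siu \cite{Si85}).

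\begin{conjecture}\label{c-GR}
If $X$ is weakly pseudoconvex, and strongly pseudoconvex at a point $x_0$, then some holomorphic function on $M$ is unbounded near $x_0$.
\end{conjecture}

For the disc bundle in the dual of a semipositive line bundle, this is a statement about sections of high tensor powers. In that setting the problem goes back to \cite{GR70}, and it was solved by Siu \cite{Si84} and by Demailly's holomorphic Morse inequalities \cite{De85}. Hsiao, Huang, Li and Shao \cite{HHLS} proved Morse inequalities on every $\ol M$ which has a holomorphic $S^1$-action transversal on $X$. They deduced that, under the convexity hypothesis of Conjecture~\ref{c-GR}, such a manifold has an infinite dimensional space of holomorphic functions \cite[Theorem 1.6]{HHLS}, and they asked which weakly pseudoconvex manifolds share this property.

Once the symmetry is dropped, projective manifolds look like the most favorable case. They have a K\"ahler metric and many meromorphic functions, and $L^2$ estimates give many holomorphic $n$-forms on $M$ (see Remark~\ref{r-positive}). In this paper, we show that the conjecture is nevertheless false there, even if one asks only for a single nonconstant function of arbitrary growth.

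Let us explain the mechanism. Write $p=(z,w)\in\C^{n-2}\times\C$ and put
\begin{equation}\label{e-Lambda}
\mu=\tfrac i2,\qquad \lambda=|\mu|^2=\tfrac14,\qquad \Lambda(z,w)=(\mu z,\lambda w),\qquad q(z,w)=z_1-w.
\end{equation}
Glue the hypersurfaces $\{u_jv_j=q(\Lambda^jp)\}$, $j=0,1,2,\ldots$, by the rule $u_{j+1}v_j=1$. The result is a family of infinite chains of annuli, parametrized by $p$. The $j$-th annulus is pinched over the hyperplane $\mu^jz_1=\lambda^jw$, and these hyperplanes accumulate. As in Forn\ae ss' non-Stein unions of Stein manifolds \cite{Fo76,Fo77}, this forces every holomorphic function to be holomorphic in $(p,u_0)$ across $u_0=0$, that is, at the infinite end of the chain. On the other hand, $\Lambda$ preserves the Siegel domain $\operatorname{Im}w>|z|^2$. Dividing by the shift $j\mapsto j+1$ winds the infinite end around a nodal rational curve, and this curve lies in a \emph{smooth} pseudoconvex boundary.

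The model just described is transcendental, and there is no reason for it to occur in a projective manifold. The main step is to show that its relevant features are already determined by the conormal bundle of the curve, which can be prescribed by blowing up.

\subsection{Main results}
The terminology used here is fixed in Section~\ref{s-prelim}. Our main result is the following.

\begin{theorem}\label{t-main}
Let $V$ be a projective manifold of dimension $n\geq3$. There are a projective manifold $M'$, a birational morphism $M'\to V$ and a domain $M\subset M'$ with smooth connected boundary $X\neq\emptyset$ such that
\begin{enumerate}
\item $X$ is weakly pseudoconvex at every point, and strongly pseudoconvex on a dense open subset of full measure;
\item every holomorphic function on $M$ is constant;
\item every smooth CR function on $X$ is constant.
\end{enumerate}
In particular, Conjecture~\ref{c-GR} fails in a rational projective threefold.
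\end{theorem}

To state the local result behind Theorem~\ref{t-main}, we need a definition. Let $Z$ be a complex manifold of dimension $n\geq3$ and let $Y\subset Z$ be an irreducible compact rational curve whose only singularity is one node. Let $\nu:\PP^1\to Y$ be the normalization, with $\nu(0)=\nu(\infty)$. Put $Y^\circ=\{(\xi,\eta)\in\C^2;\,\xi\eta=0\}$ and define a local isomorphism
\[
\pi:Y^\circ\to Y,\qquad \pi(\xi,0)=\nu(\xi),\quad \pi(0,\eta)=\nu(1/\eta).
\]
The conormal sheaf $\cC=\cI_Y/\cI_Y^2$ is locally free of rank $n-1$. At the node, the map $d:\cC\to T^*Z$ has a one dimensional kernel, which we call the \emph{nodal line}.

\begin{definition}\label{d-adm}
The curve $Y$ is \emph{admissible} if $\pi^*\cC$ has a holomorphic frame $e=(e_1,\ldots,e_{n-1})$ such that $e(1/\eta,0)=\Lambda e(0,\eta)$ for all $\eta\neq0$, and $e_1-e_{n-1}$ spans the nodal line at the origin.
\end{definition}

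\begin{theorem}\label{t-local}
Let $Y\subset Z$ be an admissible curve. Every neighborhood of $Y$ contains a relatively compact domain $U$ with smooth boundary such that
\begin{enumerate}
\item $Y\subset\partial U$, and $\partial U$ is weakly pseudoconvex everywhere and strongly pseudoconvex almost everywhere;
\item if $D$ is a germ of a smooth complex hypersurface which meets $Y$ transversally at a smooth point of $Y$, then a holomorphic function on $U$ which vanishes on $D\cap U$ is identically zero.
\end{enumerate}
\end{theorem}

By (2), on a double cover of $U$ branched along $D$, all holomorphic functions are invariant under the covering involution. We obtain Theorem~\ref{t-main} by joining two such covers whose involutions generate a contraction.

We now compare these results with earlier work. Narasimhan \cite{Na62} asked whether the hypothesis of Conjecture~\ref{c-GR} implies holomorphic convexity. Grauert \cite{Gr63} showed that it does not, but his example still has many holomorphic functions. Positive results on the Levi problem were obtained by Michel \cite{Mi76} in compact homogeneous manifolds, by Diederich and Ohsawa \cite{DO82} for real analytic boundaries in surfaces, and by Takayama \cite{Ta98} for pseudoconvex manifolds with negative canonical bundle. See \cite{Oh24} for a survey and \cite{CX26,KO26} for recent developments. Theorem~\ref{t-main} says nothing about surfaces or about real analytic boundaries.

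Several ingredients of our construction have a history. Domains with a compact curve in the boundary, obtained by dividing by a real dilation, appear in Ohsawa \cite{Oh82} and Barrett \cite{Ba86}. Diederich and Forn\ae ss \cite{DF82} used a bundle over a Hopf manifold, which is not K\"ahler, to get a smooth pseudoconvex domain without pseudoconvex exhaustion. Lemma~\ref{l-chain} is a variant of the argument of \cite{Fo76,Fo77}, and related phenomena on infinite coverings were found by Col\c toiu and Joi\c ta \cite{CJ13}. A branched cover whose functions all come from the base occurs in \cite{Fo78}. Neighborhoods of nodal curves with flat normal bundle in surfaces were studied by Ueda \cite{Ue91} and Koike \cite{Ko17}.

\begin{remark}\label{r-positive}
The modification in Theorem~\ref{t-main} cannot be omitted, for a standard reason. Let $M'$ be K\"ahler and let $M$, $x_0$ be as in Conjecture~\ref{c-GR}. Take coordinates $\zeta$ centered at $x_0$ with $\operatorname{Re}\zeta_1\leq-2|\zeta|^2$ on $\ol M$. A suitable convex increasing function of $\operatorname{Re}\zeta_1+|\zeta|^2$ extends by zero to a plurisubharmonic function on $\ol M$ which is strictly plurisubharmonic near $x_0$. With this weight, the Morrey--Kohn--H\"ormander estimate corrects a cut-off of $\zeta_1^{-n}d\zeta_1\wedge\cdots\wedge d\zeta_n$ by an $L^2$ form. This gives a holomorphic $n$-form which is unbounded near $x_0$. The same works with values in a semipositive line bundle. So Conjecture~\ref{c-GR} holds when $K_{M'}^{-1}$ is semipositive, for instance in tori and in Calabi--Yau and Fano manifolds.
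\end{remark}

\section{Preliminaries}\label{s-prelim}

\subsection{Notations and terminology}
Smooth means $C^\infty$. Domains and projective manifolds are connected. We write $\cO(W)$ for the space of holomorphic functions on $W$. Unless stated otherwise, the constants $C$ and those in $O(\cdot)$ do not depend on the index $j$.

A relatively compact open set with nonempty smooth boundary is called \emph{almost strongly pseudoconvex} if its Levi form is positive definite at almost every boundary point. Such a set is weakly pseudoconvex by continuity. The property passes to connected components. It also passes to the preimage under a generically finite morphism between projective manifolds of the same dimension which is transversal to the boundary. Indeed, a proper analytic subset meets a real hypersurface in a set of measure zero.

\subsection{Set up}\label{s-setup}
From here to the end of Section~\ref{s-domain}, $Y\subset Z$ is an admissible curve. Put
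\[
\cN=\{(\xi,\eta,p)\in\C^2\times\C^{n-1};\,\xi\eta=q(p)\}.
\]
Eliminating $z_1$ identifies $\cN$ with $\C^n$, and $w$ is one of the coordinates. On $\{\xi\neq0\}$ we can also use the coordinates $(\xi,p)$, and on $\{\eta\neq0\}$ the coordinates $(\eta,p)$. We identify $Y^\circ$ with $\{p=0\}\subset\cN$. For a small $\eps_0>0$, put
\[
N(R)=\{(\xi,\eta,p)\in\cN;\,|\xi|<R,\ |\eta|<R,\ |p|<\eps_0\}.
\]

\begin{lemma}\label{l-chart}
The map $\pi$ extends to a local biholomorphism from a neighborhood of $Y^\circ\cap\{|\xi|,|\eta|\leq5\}$ in $\cN$ to $Z$ with the following property. If $\eps_0$ is small, there is an injective holomorphic map $g:N(4)\cap\{|\eta|>1/4\}\to\cN$ with $\pi\circ g=\pi$ and
\begin{equation}\label{e-g}
\xi\circ g=1/\eta+O(|p|),\qquad p\circ g=\Lambda p+O(|p|^2).
\end{equation}
Two distinct points of $N(3)$ have the same image in $Z$ if and only if $g$ maps one to the other.
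\end{lemma}

\begin{proof}
The curve $Y^\circ$ is an open subset of the infinite cyclic cover of $Y$. That cover extends to a cover of a neighborhood of $Y$. By Siu's theorem that a Stein subvariety has a Stein neighborhood \cite{Si76}, $Y^\circ$ is therefore a closed subvariety, with ideal $\cI$, of a Stein manifold which is locally biholomorphic over $Z$. On this manifold choose holomorphic functions $\xi_0,\eta_0$ extending $\xi,\eta$, and sections $s=(s_1,\ldots,s_{n-1})$ of $\cI$ inducing $e$.

The class of $\xi_0\eta_0$ spans the nodal line. After multiplying $e$ by a constant, the class of $\xi_0\eta_0-q(s)$ in $\cI/\cI^2$ thus vanishes at the node. Hence it is the class of $\xi_0\varphi+\eta_0\psi$, for some sections $\varphi,\psi$ of $\cI$. Put $\xi=\xi_0-\psi$ and $\eta=\eta_0-\varphi$. Then $\xi\eta-q(s)$ is a section of $\cI^2$. Adding it to $s_1$, we get a tuple $p$ which induces $e$ and satisfies $\xi\eta=q(p)$.

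The map $(\xi,\eta,p)$ to $\cN$ is the identity on $Y^\circ$ and an isomorphism on conormal bundles. So it is biholomorphic near any compact subset of $Y^\circ$, and its inverse gives the extension of $\pi$. Let $g$ be the branch of $\pi^{-1}\circ\pi$ which extends $(0,\eta)\mapsto(1/\eta,0)$. Then \eqref{e-g} follows from Definition~\ref{d-adm}. The last assertion holds on $Y^\circ$, hence for small $\eps_0$ by compactness and the local injectivity of $\pi$.
\end{proof}

We also need approximate eigenfunctions of $g$.

\begin{lemma}\label{l-formal}
There are $\C^{n-1}$-valued polynomials $P_k$ in $p$, $k\geq2$, with coefficients holomorphic on $\{|\xi|,|\eta|<4\}$, such that, locally uniformly in $\xi$ and $\eta$,
\[
P_2=p,\qquad P_{k+1}=P_k+O(|p|^k),\qquad P_k\circ g=\Lambda P_k+O(|p|^k).
\]
\end{lemma}

\begin{proof}
Suppose that $P_k$ is given, and let $\Lambda_1,\ldots,\Lambda_{n-1}$ be the diagonal entries of $\Lambda$. The part of order $k$ of the $l$-th component of $P_k\circ g-\Lambda P_k$ is a sum of terms $a(\eta)p^I$, $|I|=k$, with $a$ holomorphic on $1/4<|\eta|<4$. Add $(c+\varphi(\xi)+\psi(\eta))p^I$ to the $l$-th component of $P_k$, where $\varphi(0)=\psi(0)=0$. Modulo $O(|p|^{k+1})$, this changes $a(\eta)$ by
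\[
\Lambda^I\big(c+\varphi(1/\eta)\big)-\Lambda_l\big(c+\psi(\eta)\big),\qquad \Lambda^I=\textstyle\prod_i\Lambda_i^{I_i}.
\]
Since $|I|\geq2$, either $|\Lambda^I|<1/4$ or $\Lambda^I=-1/4$. Thus $\Lambda^I\neq\Lambda_l$, and the Laurent expansion of $a$ determines $c,\varphi,\psi$ which cancel the term.
\end{proof}

We write $P=P_3$. We take $\eps_0$ so small that, for $|\xi|,|\eta|\leq3$, the map $p\mapsto P(\xi,\eta,p)$ is injective on $|p|\leq\eps_0$ and satisfies $|P|\geq|p|/2$ there.

\subsection{Holomorphic functions on chains of annuli}
Let $R>1$ and $|t|<1$. A holomorphic function $F$ on the curve $\{uv=t,\ |u|,|v|<R\}$ has a unique decomposition
\begin{equation}\label{e-split}
F=F^0+F^+(u)+F^-(v),
\end{equation}
where $F^0$ is constant and $F^\pm$ are holomorphic on the disc of radius $R$ and vanish at $0$. The three parts can be read off from the Laurent series of $F(u,t/u)$ and $F(t/v,v)$ on the annulus of radii $1/R$ and $R$. So they are bounded by $C_R\sup|F|$, and they depend holomorphically on parameters if $F$ and $t$ do.

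\begin{lemma}\label{l-chain}
Let $\Delta\subset\C^{n-1}$ be a domain which meets $\{z_1=0\}$. Let $t_j\in\cO(\Delta)$, $j\geq j_0$, satisfy $|t_j|<1$ and $\mu^{-j}t_j\to z_1$ uniformly. Let $F_j$ be holomorphic on $\{(u,v,b);\,uv=t_j(b),\ |u|,|v|<R,\ b\in\Delta\}$ and assume that
\begin{equation}\label{e-compat}
F_j(t_ju,1/u,b)=F_{j+1}(u,t_{j+1}/u,b),\qquad 1/R<|u|<R.
\end{equation}
Then there is a holomorphic function $G$ on $\Delta\times\{|x|<R\}$ such that
\[
F_j(u,v,b)=G\big(b,\,t_{j_0}(b)\cdots t_{j-1}(b)\,u\big),\qquad j\geq j_0.
\]
\end{lemma}

\begin{proof}
Comparing Laurent series in \eqref{e-compat} gives
\[
F^0_{j+1}=F^0_j,\qquad F^+_{j+1}(u,b)=F^+_j(t_ju,b),\qquad F^-_j(v,b)=F^-_{j+1}(t_{j+1}v,b).
\]
So every Taylor coefficient of $F_j^-$ in $v$ is divisible in $\cO(\Delta)$ by $t_{j+1}\cdots t_l$, for all $l>j$. Consider a closed disc in $\Delta$ which is parallel to the $z_1$-axis and centered on $\{z_1=0\}$. By Hurwitz's theorem, $t_l$ has a zero in this disc for all large $l$. The coefficient then has infinitely many zeros in the disc, counted with multiplicity, so it vanishes on the disc. These discs cover an open set. Hence $F^-_j=0$, and we can take $G=F^0_{j_0}+F^+_{j_0}$.
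\end{proof}

\section{The one-sided normal form}\label{s-normal}

In this section, we fill the forward half of the cyclic cover of a neighborhood of $Y$ by chains of annuli. No convergence of the sequence $P_k$ is needed.

\subsection{Construction of the chains}

\begin{proposition}\label{p-normal}
For every small $\eps>0$ there are holomorphic submersions $t_j$, $j\geq0$, on the ball $B=\{b=(z,w);\,|b|<\eps\}$, with $|t_j|\leq2^{-j-1}$, and injective holomorphic maps
\[
f_j:A_j=\{(u,v,b);\,uv=t_j(b),\ |u|,|v|<7/4,\ b\in B\}\longrightarrow N(3)
\]
with the following properties. The constants do not depend on $j$ or $\eps$.
\begin{enumerate}
\item[(i)] $\mu^{-j}t_j(b)=z_1-(\lambda/\mu)^jw+O(|b|^2)$, and $\mu^{-j}t_j\to z_1$ uniformly on $B$.
\item[(ii)] $g\big(f_j(t_ju,1/u,b)\big)=f_{j+1}(u,t_{j+1}/u,b)$ for $4/7<|u|<7/4$.
\item[(iii)] $|\xi\circ f_j-u|+|\eta\circ f_j-v|\leq C(2/3)^j|b|$, and for every $k\geq3$,
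\[
|\Lambda^{-j}P_k\circ f_j-b|\leq C_k2^{(2-k)j}|b|^2.
\]
\item[(iv)] The image of $f_j$ contains $O_j=\{m\in N(3/2);\,|\Lambda^{-j}P(m)|<\eps/2\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Step 1. We first solve the matching equations (ii). Let $H$ be the space of bounded holomorphic functions on the disc of radius $2$, and let $H_0\subset H$ consist of those vanishing at $0$. For a small element
\[
h=(c,a^+,a^-,\alpha,\beta)\in\C^{n-1}\times H_0^{n-1}\times H_0^{n-1}\times H\times H_0
\]
put $t=q(c)$, and define a map $f_h$ from the curve $\{uv=t,\ |u|,|v|<2\}$ to $\cN$ by
\begin{equation}\label{e-fh}
\begin{split}
\xi&=u\big(1+\alpha(u)\big)+q\big(a^-(v)\big)/v,\\
\eta&=v\big(1+\beta(v)\big)+q\big(a^+(u)\big)/u,\\
p&=c+a^+(u)+a^-(v)+(\delta,0,\ldots,0).
\end{split}
\end{equation}
The function $\delta$ is determined by the condition $\xi\eta=q(p)$. Multiplying out shows that $\delta=O(\norm h^2)$.

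For two small elements $h,h'$ and $1/2<|u|<2$, let $\mathcal E(h,h')(u)\in\C^n$ be the value of $(\xi/u,p)$ at $f_{h'}(u,t'/u)$ minus its value at $g(f_h(tu,1/u))$. It vanishes exactly when these two points agree. The map $\mathcal E$ is bounded, and it is holomorphic in $(h,h')$ for each $u$. So it is a holomorphic map into the Banach space of bounded holomorphic $\C^n$-valued functions on the annulus. We have $\mathcal E(0,0)=0$. By \eqref{e-g} and \eqref{e-fh}, the two components of its differential at $0$ are
\begin{equation}\label{e-lin}
\alpha'(u)+\beta(1/u)+\ell(u),\qquad\quad c'+a'^{+}(u)-\Lambda c-\Lambda a^-(1/u),
\end{equation}
where $\ell$ is a bounded linear function of $c,a^+,a^-,a'^{-}$ only.

Put $\kappa=2/3$. Consider the Banach space of sequences $(h_j)_{j\geq0}$ with $\sup\kappa^{-j}\norm{h_j}<\infty$, $a_0^+=0$ and $\alpha_0=0$. Near $0$, the map
\[
(h_j)_{j\geq0}\longmapsto\big(c_0,\,(\mathcal E(h_j,h_{j+1}))_{j\geq0}\big)
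\]
is holomorphic, where the target carries the same weight $\kappa^{-j}$. Its differential at $0$ is an isomorphism. Indeed, the positive, negative and constant Laurent parts of the second expression in \eqref{e-lin} prescribe $a^+_{j+1}$, $a_j^-$ and $c_{j+1}-\Lambda c_j$. This recursion has a unique solution with given $c_0$, and the solution is $O(\kappa^j)$ because $\Lambda$ has norm $1/2<\kappa$. The nonnegative and negative parts of the first expression then prescribe $\alpha_{j+1}$ and $\beta_j$.

The inverse function theorem now gives $h_j=h_j(c_0)$, holomorphic for $c_0$ in a fixed ball about $0$, with $\mathcal E(h_j,h_{j+1})=0$ and $\norm{h_j}\leq C\kappa^j|c_0|$. Put $f_j=f_{h_j}$ and $t_j=q(c_j)$. The second component of the equation yields
\[
\norm{a_j^\pm}+|c_{j+1}-\Lambda c_j|\leq C\kappa^{2j}|c_0|^2.
\]
Since $\kappa^2<|\mu|$, it follows that
\begin{equation}\label{e-cj}
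\mu^{-j}c_j=(\Lambda/\mu)^jc_0+O(|c_0|^2),\qquad p\circ f_j=c_j+O(\kappa^{2j}|c_0|^2)=O(2^{-j}|c_0|),
\end{equation}
and that $\mu^{-j}c_j$ converges uniformly to a vector $(z^\infty(c_0),0)$. We shrink the ball so that $|t_j|\leq2^{-j-1}$.

Step 2. We now replace $c_0$ by a parameter defined at infinity. Fix $k\geq3$, put $F_j=\Lambda^{-j}P_k\circ f_j$, and decompose $F_j$ as in \eqref{e-split}. In this step the constants depend on $k$. By \eqref{e-cj} and Lemma~\ref{l-formal}, we have $F_j=O(2^j)$ and
\[
F_{j+1}(u,t_{j+1}/u)-F_j(t_ju,1/u)=O(2^{(2-k)j}).
\]
We split this into Laurent parts and use the Schwarz lemma. This gives $F^0_{j+1}-F^0_j=O(2^{(2-k)j})$ and
\[
\norm{F^+_{j+1}}\leq2^{-j}\norm{F_j^+}+C2^{(2-k)j},\qquad \norm{F^-_j}\leq2^{-j}\norm{F^-_{j+1}}+C2^{(2-k)j}.
\]
Iterating these inequalities, and using $\norm{F_j^-}=O(2^j)$ in the second one, we get $\norm{F_j^\pm}=O(2^{(2-k)j})$. Hence $F_j^0$ converges to a holomorphic map $\Phi(c_0)$, and
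\begin{equation}\label{e-phase}
|F_j^0-\Phi|+\norm{F_j^+}+\norm{F_j^-}\leq C2^{(2-k)j}.
\end{equation}
The limit does not depend on $k$, because $\Lambda^{-j}(P_k-P)\circ f_j=O(2^{-j})$. Its $z$-component is $z^\infty$.

For each fixed $j$, \eqref{e-cj} gives $F_j=c_0+O(|c_0|^2)$. Thus $\Phi(c_0)=c_0+O(|c_0|^2)$, and the three functions in \eqref{e-phase} vanish to second order at $c_0=0$. By the Schwarz lemma, we can insert a factor $|c_0|^2$ on the right side of \eqref{e-phase}. We take $b=\Phi(c_0)$ as the new parameter. Then (i), (ii) and (iii) hold, and (i) shows that $dt_j\neq0$ on $B$ if $\eps$ is small.

Step 3. It remains to prove injectivity and (iv). The first two lines of \eqref{e-fh}, together with $F_j^0+F_j^+(u)+F_j^-(v)$ for $k=3$, define a map $\Theta_j$ on the whole set $\{|u|,|v|<2,\ |b|<2\eps\}\subset\C^{n+1}$. On $A_j$ we have $\Theta_j=J_j\circ f_j$, where $J_j=(\xi,\eta,\Lambda^{-j}P)$ is injective on $N(3)$.

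After dividing the last $n-1$ coordinates of the source and the target by $\eps$, the map $\Theta_j$ differs from the identity by $O(\eps)$. So for small $\eps$ it is injective on $\{|u|,|v|<7/4,\ |b|<\eps\}$, and the image of this set contains $J_j(O_j)$. In particular $f_j$ is injective, hence open. Thus $\Theta_j^{-1}\circ J_j$ maps a nonempty open subset of $O_j$ into $A_j$.

The set $O_j$ is connected. Indeed, every component of a fiber of $P$ in $O_j$ is a closed analytic set of positive dimension in $\{|\xi|,|\eta|<3/2\}$, so it meets $\{|\xi|>1\}$ or $\{|\eta|>1\}$. In the coordinates $(\xi,P)$ and $(\eta,P)$, these two parts of $O_j$ are products of an annulus and an ellipsoid, and they are joined by $Y^\circ\cap O_j$. By analytic continuation, $\Theta_j^{-1}\circ J_j$ maps all of $O_j$ into $A_j$. Since $J_j$ is injective, (iv) follows.
\end{proof}

\subsection{The shift map}
Fix a small $\eps$. On $N_j=N(3/2)\cap f_j(A_j)$ write $f_j^{-1}=(u_j,v_j,p_j)$, and put
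\begin{equation}\label{e-xj}
x_j=t_0(p_j)\cdots t_{j-1}(p_j)\,u_j,\qquad\text{so that}\quad|x_j|\leq2\cdot2^{-j(j+1)/2}.
\end{equation}
Suppose that $m$ and $g(m)$ lie in $N(3/2)$. By (ii) and (iii), $m\in N_j$ if and only if $g(m)\in N_{j+1}$, and in that case
\begin{equation}\label{e-equiv}
(p_{j+1},x_{j+1})(g(m))=(p_j,x_j)(m).
\end{equation}
The next lemma compares consecutive indices at one and the same point.

\begin{lemma}\label{l-shift}
There are a ball $B'\subset B$ about $0$ and a holomorphic map $\sigma$ on $B'\times\{|x|<5/4\}$ such that $(p_{j+1},x_{j+1})=\sigma(p_j,x_j)$ at all points of $N_j$ with $p_j\in B'$ and $|u_j|,|v_j|<5/4$. For $|x|\leq1$ we have
\begin{equation}\label{e-sigma}
\sigma(b,x)=\big(\Lambda^{-1}b,\ q(\Lambda^{-1}b)\,x\big)+x\,O(|b|^2).
\end{equation}
\end{lemma}

\begin{proof}
If $B'$ is small, then by (iii) and (iv), $f_j$ maps $A_j\cap\{|u|,|v|<5/4,\ b\in B'\}$ into $N_{j+1}$. By \eqref{e-equiv}, the maps $(p_{j+1},x_{j+1})\circ f_j$ satisfy \eqref{e-compat}. Lemma~\ref{l-chain} gives $\sigma$. Letting $j\to\infty$ in (iii) and \eqref{e-xj}, we get $\sigma(b,0)=(\Lambda^{-1}b,0)$.

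For $j=0$ and $|x|=1$, (iii) gives $p_1=\Lambda^{-1}b+O(|b|^2)$ and $u_1=x+O(|b|)$. Then (i) gives $x_1=t_0(p_1)u_1=q(\Lambda^{-1}b)x+O(|b|^2)$. This is \eqref{e-sigma} on $|x|=1$, and the Schwarz lemma extends it to $|x|\leq1$.
\end{proof}

\section{Pseudoconvex domains along an admissible curve}\label{s-domain}

The goal of this section is Theorem~\ref{t-local}. We choose four constants $L,\tau,K,T$, in this order.

\subsection{The defining function}
On $\C^{n-1}$ put
\[
\rho(p)=L|z|^2-\operatorname{Im}w,\qquad \langle p\rangle=(L^2|z|^4+|w|^2)^{1/2},\qquad S=\{\rho\leq0,\ 1/3\leq\langle p\rangle\leq3\}.
\]
Both functions are multiplied by $\lambda$ under $\Lambda$. On $S$ we have $1/5\leq|w|\leq3$ and $|z|^2\leq3/L$. Fix $L$ so large that
\begin{equation}\label{e-L}
q\circ\Lambda^i\neq0\ \text{ on }S,\qquad -1\leq i\leq4.
\end{equation}
Let $\chi\geq0$ be a smooth function which is positive exactly on $\{1/3<\langle p\rangle<3\}$ and satisfies $\sum_{i\in\mathbb Z}\chi\circ\Lambda^i=1$ on $\C^{n-1}\setminus\{0\}$. Let $\phi\geq0$ be a smooth $\Lambda$-invariant function on $\C^{n-1}\setminus\{0\}$ which equals $(\arg w)^2+|z|^2/|w|$ near $S$, where $-\pi/2<\arg w<3\pi/2$. In the coordinates $(z/\sqrt w,\log w)$ one sees that $\phi$ is strictly plurisubharmonic near $S$.

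For small $\tau>0$ put $\tilde P=P/\tau$, $\tilde p_j=p_j/\tau$ and
\[
N'=\{m\in N(9/8);\,\langle\tilde P(m)\rangle<\lambda^2\}.
\]
The neighborhoods $\pi(N')$ shrink to $Y$ as $\tau\to0$. On $N'\cap N_j$ we have $|u_j|,|v_j|<5/4$. By (iii) and (iv), wherever one of $\tilde p_j$ and $\Lambda^{-j}\tilde P$ lies in a fixed bounded set, both are defined and they differ by $O(\tau)$. In particular, for small $\tau$,
\begin{equation}\label{e-supp}
\chi(\tilde p_j)>0\quad\Longrightarrow\quad\lambda^{j+1}<\langle\tilde P\rangle<\lambda^{j-1},
\end{equation}
and at each point of $N'\setminus Y^\circ$ we have $\chi(\tilde p_j)>0$ for some $j$. Define on $N'$
\begin{equation}\label{e-r}
r=\sum_{j\geq0}\lambda^j\chi(\tilde p_j)\Big(\rho(\tilde p_j)+Te^{K\phi(\tilde p_j)}|x_j|^2\Big),
\end{equation}
where the $j$-th term is extended by zero outside $N_j$. Each term is smooth and vanishes near $Y^\circ$. The sum is locally finite off $Y^\circ$, and the terms with $j\leq1$ vanish. By \eqref{e-equiv},
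\begin{equation}\label{e-rg}
r(g(m))=\lambda r(m)\qquad\text{if }m,\ g(m)\in N'.
\end{equation}

\begin{lemma}\label{l-smooth}
The function $r$ is smooth on $N'$. Along $Y^\circ$ we have $r=0$ and $dr\neq0$.
\end{lemma}

\begin{proof}
Fix $l\geq1$ and put $k=2l+3$. By homogeneity, $\rho(P_k/\tau)=\sum_{j\in\mathbb Z}\lambda^j(\chi\rho)(\Lambda^{-j}P_k/\tau)$. So near $Y^\circ$, the difference $r-\rho(P_k/\tau)$ is the sum over large $j$ of
\[
R_j=\lambda^j\Big((\chi\rho)(\tilde p_j)-(\chi\rho)(\Lambda^{-j}P_k/\tau)+T(\chi e^{K\phi})(\tilde p_j)|x_j|^2\Big).
\]
For large $j$ we have $|\Lambda^{-j}P|<\eps/4$ on the support of $R_j$. By (iv), the ball of radius $c4^{-j}$ about any point of this support lies in $N_j$, for some $c>0$. On $N_j$, the holomorphic maps $p_j$ and $\Lambda^{-j}P_k$ are uniformly bounded and differ by $O(2^{(2-k)j})$. Cauchy's estimates and \eqref{e-xj} give
\[
\norm{R_j}_{C^l}\leq C4^{lj}\big(2^{(2-k)j}+2^{-j^2}\big).
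\]
The right side is summable, and each $R_j$ vanishes near $Y^\circ$. Hence $r$ is of class $C^l$ and has the same $l$-jet as $\rho(P_k/\tau)$ along $Y^\circ$. In particular $dr=-\tau^{-1}d\operatorname{Im}w\neq0$ there.
\end{proof}

\subsection{The Levi form}

\begin{lemma}\label{l-levi}
If $\tau$ is small, $K$ is large, and then $T$ is large, the following hold.
\begin{enumerate}
\item $\{r\leq0\}\subset\{\langle\tilde P\rangle<\lambda^4\}$.
\item $dr\neq0$ on $\{r=0\}$.
\item The Levi form of $r$ is positive definite at almost every point of $\{r=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m\in N'\setminus Y^\circ$ and $r(m)\leq0$. Then some term of \eqref{e-r} with $\chi(\tilde p_j)>0$ is nonpositive at $m$. For this $j$,
\begin{equation}\label{e-near}
\tilde p_j(m)\in S,\qquad T|x_j(m)|^2\leq3.
\end{equation}
We have $|x_j|\geq\frac12|t_0(p_j)\cdots t_j(p_j)|$. By (i) and \eqref{e-L}, the functions $t_0,\ldots,t_4$ have no zeros on $\tau S$ if $\tau$ is small. So for large $T$, \eqref{e-near} forces $j\geq5$, and (1) follows from \eqref{e-supp}.

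Next we express $r$ near $m$ in terms of $(\tilde p_j,x_j)$. By \eqref{e-supp}, only the indices $j-1,j,j+1$ contribute there. In the rescaled variable, $\sigma$ becomes a map
\[
\tilde\sigma(b,x)=\big(\Lambda^{-1}b+x\,O(\tau),\ \tau x\,(q(\Lambda^{-1}b)+O(\tau))\big),
\]
with $\tilde\sigma(\tilde p_{j-1},x_{j-1})=(\tilde p_j,x_j)$ and $\tilde\sigma(\tilde p_j,x_j)=(\tilde p_{j+1},x_{j+1})$ near $m$. By \eqref{e-L}, $\tilde\sigma$ maps a neighborhood of $\Lambda S\times\{0\}$ biholomorphically onto a neighborhood of $S\times\{0\}$. The formula also gives $|x_{j-1}|\leq C\tau^{-1}|x_j|$ and $\tilde p_{j-1}=\Lambda\tilde p_j+O(|x_{j-1}|)$ at $m$. So for large $T$, the point $(\tilde p_{j-1},x_{j-1})$ lies in the first of these neighborhoods. Therefore, near $m$,
\[
r=\lambda^j\,\hat r(\tilde p_j,x_j),\qquad
\hat r=\sum_{i=-1}^1\lambda^i\big(\chi\rho+T\chi e^{K\phi}|x|^2\big)\circ\tilde\sigma^i=r_0+T|x|^2r_1.
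\]
The functions $r_0,r_1$ are smooth near $S\times\{0\}$ and do not depend on $T$ or $j$. By homogeneity, $r_0(b,0)=\rho(b)$ and $r_1(b,0)=e^{K\phi(b)}h(b)$. Here $h$ does not depend on $K$, and $h>0$ near $S$ by \eqref{e-L}.

Fix $K$ so that $K\phi+\log h$ is strictly plurisubharmonic near $S$. Put $x'=\sqrt T\,x$. As $T\to\infty$, the function $\hat r$ converges in $C^2$, near $S\times\{|x'|^2\leq3\}$, to
\[
r_\infty=\rho(b)+e^{K\phi(b)}h(b)|x'|^2.
\]
The differential of $r_\infty$ does not vanish. Where $x'\neq0$, $r_\infty$ is strictly plurisubharmonic. Where $x'=0$, its complex Hessian is $L|dz|^2+e^{K\phi}h|dx'|^2$, which is positive definite on $\ker\partial\rho$. By compactness, for large $T$ the set $\{\hat r=0\}$ is a smooth strongly pseudoconvex hypersurface at all of its points in $S\times\{T|x|^2\leq3\}$.

Now let $r(m)=0$. If $x_j(m)\neq0$, then $(\tilde p_j,x_j)$ are holomorphic coordinates at $m$. So $dr(m)\neq0$ and the Levi form is positive definite at $m$.

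If $x_j(m)=0$, then $u_j(m)=0$, or else $u_j(m)\neq0$ and $t_i(p_j(m))=0$ for some $i<j$. In the first case put $i=j$ and $E=\{u_j=0\}$. In the second case put $E=\{t_i(p_j)=0\}$. In both cases $E$ is a smooth complex hypersurface at $m$, on which $x_j=0$, and $\tilde p_j$ is a submersion from $E$ to $\Sigma_i=\{b;\,t_i(\tau b)=0\}$. On $E$ we have $r=\lambda^j\rho(\tilde p_j)$.

So it is enough to check that $\Sigma_i$ is not tangent to $\{\rho=0\}$ at a point $b\in S$. By (i), $\Sigma_i$ is defined by a function which is $O(\tau)$-close in $C^1$ to the linear form $z_1-(\lambda/\mu)^iw$, uniformly in $i$. At $b\in\Sigma_i\cap S$, the differential of this function has norm at least $1/2$, and its value on the vector $b$ is $O(\tau)$. On the other hand, if $\rho(b)=0$, the value of $\partial\rho$ on the vector $b$ is $L|z|^2+\frac{\sqrt{-1}}2w=\frac{\sqrt{-1}}2\ol w$, which has modulus at least $1/10$. For small $\tau$ the two covectors are thus not proportional. With Lemma~\ref{l-smooth}, this proves (2).

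Finally, $Y^\circ$ and the countably many complex hypersurfaces $\{x_j=0\}$ meet $\{r=0\}$ in a set of measure zero. This proves (3).
\end{proof}

\subsection{Proof of Theorem~\ref{t-local}}
Take $\tau$ so small that $\pi(N')$ lies in the given neighborhood of $Y$, and put $U_0=\pi(\{r<0\})$. By Lemma~\ref{l-chart} and \eqref{e-rg}, the sign of $r$ is constant on the fibers of $\pi|_{N'}$. Suppose that $r(m)\leq0$ and that $|\xi|$ or $|\eta|$ exceeds $17/16$ at $m$. Then $g^{-1}(m)$ or $g(m)$ has $|\xi|,|\eta|\leq17/16$, and it lies in $N'$ by Lemma~\ref{l-levi}(1). So $\pi(\{r\leq0\})$ is the image of the compact set $\{r\leq0,\ |\xi|,|\eta|\leq17/16\}$. Hence $U_0\Subset\pi(N')$, and $U_0$ is almost strongly pseudoconvex by Lemmas~\ref{l-smooth} and~\ref{l-levi}.

Let $\Delta$ be a small ball about the point $z=0$, $w=\sqrt{-1}\,\tau$, on which $\rho(b/\tau)<-1/2$. Put $A_j'=A_j\cap\{|u|,|v|<10/9,\ b\in\Delta\}$. By (iii) and \eqref{e-xj}, $f_j(A_j')\subset N'$ for large $j$, and $\lambda^{-j}r\circ f_j-\rho(b/\tau)$ tends to $0$ uniformly on $A_j'$. So $\pi f_j(A_j')\subset U_0$ for all $j\geq j_0$. These sets are connected, and consecutive ones overlap by (ii). Let $U$ be the component of $U_0$ which contains them. They accumulate at every point of $Y$, so $Y\subset\partial U$. This proves (1).

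Let $F\in\cO(U)$ vanish on $D\cap U$. By Lemma~\ref{l-chain} there is a holomorphic function $G$ on $\Delta\times\{|x|<10/9\}$ with
\[
F\circ\pi\circ f_j=G(b,\,t_{j_0}\cdots t_{j-1}u)\quad\text{on }A'_j,\qquad j\geq j_0.
\]
Fix $b\in\Delta$ with $t_j(b)\neq0$ for all $j$. Such points are dense in $\Delta$. The point where $D$ meets $Y$ is $\pi(\zeta,0)$ or $\pi(0,\zeta)$, with $0<|\zeta|\leq1$. Accordingly, the maps $u\mapsto\pi f_j(u,t_j/u,b)$ or $v\mapsto\pi f_j(t_j/v,v,b)$ converge near $\zeta$ to a parametrization of $Y$. By Hurwitz's theorem, their images meet $D$ for all large $j$. At these intersection points the numbers $t_{j_0}\cdots t_{j-1}u$ are nonzero and tend to $0$. So the zeros of $G(b,\cdot)$ accumulate at $0$. Hence $G=0$, and $F$ vanishes on an open subset of $U$. This proves (2). \qed

\section{Domains without holomorphic functions}\label{s-global}

In this section, we deduce Theorem~\ref{t-main} from Theorem~\ref{t-local}. Three lemmas of a standard nature are postponed to the Appendix.

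\subsection{Admissible curves in rational manifolds}

\begin{proposition}\label{p-exist}
Let $Y_0\subset\PP^2\subset\PP^n$, $n\geq3$, be a nodal cubic. There is a composition $\beta:Z\to\PP^n$ of blow-ups along smooth centers, which is an isomorphism over all but finitely many points of $Y_0$, such that the strict transform $Y$ of $Y_0$ is admissible.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the vector bundle on $Y_0$ obtained from the trivial bundle on $Y^\circ$, with frame $e$, by the gluing rule in Definition~\ref{d-adm}. It is a sum of line bundles of degree zero. The conormal bundle of $Y_0$ is $\cC_0=\cO(-3)\oplus\cO(-1)^{n-2}$. So $\mathcal Hom(\cC_0,\mathcal F)$ is a sum of line bundles of degree at least $3$ on an integral curve of arithmetic genus one, and it is globally generated.

Choose a homomorphism $\cC_0\to\mathcal F$ which is an isomorphism at the node and maps the nodal line to $\C(e_1-e_{n-1})$. It is injective, and its cokernel is supported at finitely many smooth points. Thus there are locally free sheaves $\cC_0\subset\cC_1\subset\cdots\subset\cC_l=\mathcal F$ such that each quotient $\cC_{i+1}/\cC_i$ has length one and is supported at a smooth point.

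Suppose that $\cC_i$ is the conormal bundle of the curve in a projective manifold $Z_i$. Let $y$ be the support of $\cC_{i+1}/\cC_i$ and let $\zeta$ be a coordinate on the curve centered at $y$. Near $y$, the sheaf $\cC_{i+1}$ is generated by $\cC_i$ and $s/\zeta$, for a section $s$ of $\cC_i$ with $s(y)\neq0$. It depends only on the covector $s(y)\in T_y^*Z_i$.

Take two general hypersurfaces of high degree through $y$, the first transversal to the curve and the second with conormal $s(y)$. By Bertini's theorem their intersection is smooth, and it meets the curve only at $y$. In suitable coordinates $(\zeta,s_1,\ldots,s_{n-1})$ with $ds_1(y)=s(y)$, the curve is $\{s_1=\cdots=s_{n-1}=0\}$ and the intersection is $\{\zeta=s_1=0\}$. Let $Z_{i+1}$ be the blow-up along this intersection. The strict transform of the curve is defined by $s_1/\zeta,s_2,\ldots,s_{n-1}$, so its conormal bundle is $\cC_{i+1}$. Nothing changes near the node, and $Z=Z_l$ has the required property.
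\end{proof}

\subsection{Two inversions of the quadric}
Let $Q=\{x_0x_{n+1}=x_1^2+\cdots+x_n^2\}\subset\PP^{n+1}$. For $c=1,2$ put
\[
\iota_c(x)=[x_{n+1}/c:x_1:\cdots:x_n:cx_0],\qquad \pi_c(x)=[cx_0+x_{n+1}:x_1:\cdots:x_n].
\]
Then $\pi_c:Q\to\PP^n$ is a double cover with involution $\iota_c$, branched along a smooth quadric $D_c$. Both involutions exchange $o=[1:0:\cdots:0]$ and $o'=[0:\cdots:0:1]$. In the coordinates $y=(x_1,\ldots,x_n)/x_0$ at $o$, we have
\begin{equation}\label{e-dilation}
\iota_1\circ\iota_2(y)=y/2.
\end{equation}

\begin{proposition}\label{p-quadric}
There are a projective manifold $Q'$, a birational morphism $Q'\to Q$ and an almost strongly pseudoconvex domain $\Omega\subset Q'$ with $\cO(\Omega)=\C$.
\end{proposition}

\begin{proof}
Step 1. We first place two double covers of $U$ in one manifold. Let $\beta:Z\to\PP^n$ and $Y$ be as in Proposition~\ref{p-exist}. Let $\Gamma\subset\PP^n$ be the set over which $\beta$ is not an isomorphism. It has codimension at least two. For $a=(a_1,a_2)\in\operatorname{Aut}(\PP^n)^2$ put $Y_c=(a_c\pi_c)^{-1}(Y_0)$. Since $n\geq3$, a general $a$ satisfies the following open conditions:
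\begin{itemize}
\item $Y_1\cap Y_2=\emptyset$, and $a_c\pi_c(o)\notin Y_0\cup\Gamma$;
\item $a_cD_c$ meets $Y_0$ transversally, at smooth points outside $\Gamma$.
\end{itemize}
Fix such an $a^0$. Choose domains $G_c\subset Q$ such that $G_c$ contains $o$ and meets $Y_c$, and the closure of $G_c\cup\iota_cG_c$ is disjoint from $Y_{3-c}$. Next, take $U\subset Z$ as in Theorem~\ref{t-local}, inside a sufficiently small neighborhood of $Y$. Then, for all $a$ near $a^0$, the sets $K_c=(a_c\pi_c)^{-1}(\beta(\ol U))$ are disjoint and do not contain $o$ or $o'$, the set $K_{3-c}$ is disjoint from $G_c\cup\iota_cG_c$, and $G_c$ still meets $Y_c$.

We apply Lemma~\ref{l-trans} to $(\pi_1,\pi_2):Q\to\PP^n\times\PP^n$ and $\beta\times\beta$. It gives $a$ near $a^0$ such that
\[
Q'=\{(x,\zeta_1,\zeta_2)\in Q\times Z\times Z;\,a_c\pi_c(x)=\beta(\zeta_c),\ c=1,2\}
\]
is a smooth modification of $Q$, and the two projections $\varpi_c:Q'\to Z$ are transversal to $\partial U$. They have degree two. The sets $W_c=\varpi_c^{-1}(U)$ are almost strongly pseudoconvex and have disjoint closures.

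Step 2. We claim that every $F\in\cO(W_c)$ is invariant under the birational involution $\iota_c$. For a general $\zeta\in U$, with preimages $m$ and $m'$, put $\delta(\zeta)=(F(m)-F(m'))^2$. Since $\varpi_c$ is proper, $\delta$ is locally bounded on $U$, so it extends holomorphically to $U$. Let $D$ be the germ of $\beta^{-1}(a_cD_c)$ at a point of $Y$. The map $Q'\to Q$ is an isomorphism outside a subset of $Q$ of codimension at least two. So $m$ and $m'$ come together over a general point of $D$, and $\delta=0$ on $D\cap U$. Theorem~\ref{t-local} gives $\delta=0$, and the claim follows.

Step 3. We now join $W_1$ and $W_2$. Remove from $G_c$ the fixed set of $\iota_c$, the set over which $Q'\to Q$ is not an isomorphism, and the image of the latter under $\iota_c$. Then $G_c$ becomes a domain in $Q'$ which contains $o$ and meets $W_c$. On it, $\iota_c$ is biholomorphic and $\varpi_c\circ\iota_c=\varpi_c$.

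The component of $G_c\setminus\ol W_c$ containing $o$ has a nonempty open subset of $G_c\cap\partial W_c$ in its boundary. So we can join $o$ inside this component to a strongly pseudoconvex point of $G_c\cap\partial W_c$, by an arc $\gamma_c$ which is straight at that point in the sense of Lemma~\ref{l-handle}. Near $o$, we let $\gamma_1$ and $\gamma_2$ be the two halves of the real $y_1$-axis. By \eqref{e-dilation}, $\iota_1\gamma_1$ and $\iota_2\gamma_2$ then fit together smoothly at $o'$. After a small perturbation away from the endpoints, $\gamma_1\cup\gamma_2$ and $\iota_1\gamma_1\cup\iota_2\gamma_2$ are disjoint embedded arcs. They meet $\ol W_1\cup\ol W_2$ only at their ends, where they are straight. Applying Lemma~\ref{l-handle} twice, we get an almost strongly pseudoconvex open set $W$ containing $W_1$, $W_2$ and both arcs.

Let $F\in\cO(W)$. The function $F-F\circ\iota_c$ is holomorphic in a connected neighborhood of $\gamma_c$, and by Step 2 it vanishes on an open part of this neighborhood. Hence $F\circ\iota_1=F=F\circ\iota_2$ near $o$. By \eqref{e-dilation}, $F(y/2)=F(\iota_1(y/2))=F(\iota_2(y))=F(y)$ for small $y$. So $F$ is constant near $o$. Let $\Omega$ be the component of $W$ containing $o$. Every holomorphic function on $\Omega$ extends by zero to $W$, so $\cO(\Omega)=\C$.
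\end{proof}

\subsection{Proof of Theorem~\ref{t-main}}
There is a finite morphism $V\to\PP^n$, and $\PP^n$ is birational to $Q$. Resolving the indeterminacy, we get a smooth projective modification $V'\to V$ and a generically finite morphism $V'\to Q$. The group $SO(n+2,\C)$ acts transitively on $Q$. So Lemma~\ref{l-trans} gives a smooth projective modification $M'\to V'$ and a generically finite morphism $\varpi:M'\to Q'$ transversal to $\partial\Omega$. Let $M$ be a component of $\varpi^{-1}(\Omega)$. It is almost strongly pseudoconvex, which is (1).

Let $F\in\cO(M)$ and extend it by zero to $\varpi^{-1}(\Omega)$. The elementary symmetric functions of its values on a general fiber are locally bounded on $\Omega$. They extend holomorphically to $\Omega$, so they are constant. Thus $F$ takes finitely many values, and (2) follows.

By Lemma~\ref{l-CR}, (2) implies (3). Since locally constant functions are CR, (3) shows that $X$ is connected. \qed

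\section{Appendix}

We collect here the three lemmas used in Section~\ref{s-global}. The first one is the usual transversality of a general translate.

\begin{lemma}\label{l-trans}
Let a connected complex algebraic group $G$ act transitively on a projective manifold $E$. Let $\alpha:V\to E$ and $\beta:Z\to E$ be morphisms of projective manifolds, with $\beta$ birational, and let $H_1,\ldots,H_l\subset Z$ be smooth real hypersurfaces. For almost every $a\in G$, the set $V_a=\{(x,\zeta);\,a\alpha(x)=\beta(\zeta)\}$ is a projective manifold, $V_a\to V$ is birational, and $V_a\to Z$ is transversal to each $H_i$.
\end{lemma}

\begin{proof}
Since the action is transitive, $I=\{(a,x,\zeta);\,a\alpha(x)=\beta(\zeta)\}$ is a manifold and $I\to V\times Z$ is a submersion. So the preimages $I_i\subset I$ of the $H_i$ are smooth real hypersurfaces. By Sard's theorem, almost every $a$ is a regular value of $I\to G$ and of all the maps $I_i\to G$. For such $a$, the fiber $V_a$ is smooth and transversal to each $I_i$. It is connected, because $V$ and the fibers of $\beta$ are connected. Finally, for almost every $a$, the set $a\alpha(V)$ meets the open set over which $\beta$ is an isomorphism. Then $V_a\to V$ is birational.
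\end{proof}

The second lemma is the simplest case of the construction of strongly pseudoconvex handles \cite{El90,FK03}. We give a proof because the change has to be confined to a neighborhood of the arc. An arc ending at a point of $\partial W$ is called \emph{straight} there if, in some holomorphic coordinates $\zeta$ centered at this point, $W\subset\{\operatorname{Re}\zeta_1<0\}$ and the arc is the nonnegative real $\zeta_1$-axis. Straight arcs exist at every strongly pseudoconvex point.

\begin{lemma}\label{l-handle}
Let $W$ be an almost strongly pseudoconvex open set. Let $\gamma$ be a smooth embedded arc which meets $\ol W$ only at its two ends. Assume that $\partial W$ is strongly pseudoconvex and $\gamma$ is straight at both ends. Then there is an almost strongly pseudoconvex open set $W'\supset W\cup\gamma$ which coincides with $W$ outside a prescribed neighborhood of $\gamma$.
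\end{lemma}

\begin{proof}
Let $\varrho$ be a global defining function of $W$ which is strictly plurisubharmonic near the ends of $\gamma$. Prolong $\gamma$ slightly along the negative axes. Near the prolonged arc choose smooth functions $h$ and $s\geq0$ as follows. Near the ends, $h=\operatorname{Re}\zeta_1$ and $s=(\operatorname{Im}\zeta_1)^2+\sum_{i\geq2}|\zeta_i|^2$. On the interior of $\gamma$, $h>0$. The function $s$ vanishes exactly on the prolonged arc, with nondegenerate normal Hessian. Then $s$ is strictly plurisubharmonic near the arc.

Fix a small $h_0>0$, and then a thin tube $O=\{s<\delta,\ h>-\delta\}$, $\delta<1$. We can assume that $\ol O\cap\{h\leq h_0\}$ lies in the two charts, that $\varrho$ is strictly plurisubharmonic there, and that $\varrho>0$ on $\ol O\cap\{h>0\}$.

Subtract from $\varrho$ a $C^2$-small nonnegative function which has compact support in $O\cap\{h<h_0\}$ and is positive at the ends of $\gamma$. The result $\varrho_1$ is negative on $\gamma\cap\{h\leq3\epsilon\}$, for some $0<\epsilon<h_0/3$. Let $\chi_1,\chi_2:\mathbb R\to[0,1]$ be smooth, with $\chi_i=0$ on $(-\infty,i\epsilon]$ and $\chi_i=1$ on $[(i+1)\epsilon,\infty)$. Put
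\[
\varrho_2=\varrho_1+C_1\chi_1(h)s-C_2\chi_2(h).
\]
For large $C_2$, $\varrho_2<0$ on $\gamma$. For large $C_1$, $\varrho_2$ is then strictly plurisubharmonic along $\gamma$, hence on $\{h\leq\epsilon\}\cup\{s\leq\delta'\}$ for some $0<\delta'<\delta$.

Put $\theta=e^{k(h-\epsilon/2)}s$. For large $k$, the set $\{\theta\leq2\}$ is contained in $\{h\leq\epsilon\}\cup\{s\leq\delta'\}$, and $\theta$ is plurisubharmonic on it. In the charts this is a direct computation. On $\{h\geq h_0\}$, the complex Hessian of $\theta$ is a positive multiple of that of $s$ plus $O(k\sqrt s+k^2s)$, and $s$ is exponentially small in $k$ where $\theta\leq2$.

Let $\Psi$ be a smooth convex nondecreasing function which vanishes on $(-\infty,1]$, with $\Psi(2)>\sup_O|\varrho_2|$. Put $\varrho_3=\varrho_2+\Psi(\theta)$. This function is positive on $\{\theta\geq2\}$, strictly plurisubharmonic on $\{\theta\leq2\}$, and negative on $\gamma\cup(W\cap O)$. Near $\partial O$, it equals $\varrho$ where $h\leq\epsilon/2$, and both functions are positive where $h\geq\epsilon/2$.

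The zeros of $\varrho_3$ at which $d\varrho_3=0$ thus form a compact subset of $O$. Let $\chi_0\geq0$ have compact support in $O$ and equal $1$ near this set. For a small regular value $t>0$ of $\varrho_3$, the set $W'=(W\setminus O)\cup\{m\in O;\,\varrho_3(m)<t\chi_0(m)\}$ has the required properties.
\end{proof}

The last lemma follows the Bochner argument of Siu \cite{Si80}.

\begin{lemma}\label{l-CR}
Let $M$ be an almost strongly pseudoconvex domain in a K\"ahler manifold $(M',\omega)$ of dimension $n\geq2$. Every smooth CR function on $X=\partial M$ extends holomorphically to $M$.
\end{lemma}

\begin{proof}
Let $u\in C^\infty(\ol M)$ be the harmonic extension and let $\varrho$ be a defining function. Along $X$ we have $\ddbar u=a\,\ddbar\varrho$ for a smooth function $a$. Let $\vartheta$ be the real form $\sqrt{-1}\,\ddbar\varrho|_X$. By Stokes' theorem,
\[
\int_M\partial\ddbar u\wedge\ol{\partial\ddbar u}\wedge\omega^{n-2}
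=\int_X\ddbar u\wedge d(\partial\ol u)\wedge\omega^{n-2}
=\int_X|a|^2\,\vartheta\wedge d\vartheta\wedge\omega^{n-2}.
\]
The form $\partial\ddbar u$ is primitive, so the left side is a negative multiple of its squared $L^2$ norm. The density $\vartheta\wedge d\vartheta\wedge\omega^{n-2}$ is a positive multiple of the trace of the Levi form, so it is positive almost everywhere. Hence $\partial\ddbar u=0$ and $a=0$. Thus $\partial\ol u$ is a holomorphic $1$-form on $M$ whose coefficients vanish on $X$. It is therefore zero, and $u$ is holomorphic.
\end{proof}

\end{document}
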